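\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Hypothesis}[Theorem]{Hypothesis}
\numberwithin{equation}{section}

\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\E{\mathbb E}
\def\P{\mathbb P}
\def\cH{\mathcal H}
\def\cJ{\mathcal J}
\def\cA{\mathcal A}
\def\cL{\mathcal L}
\def\cU{\mathcal U}
\def\cZ{\mathcal Z}
\def\fL{\mathfrak L}
\def\fn{\mathfrak n}
\def\eps{\varepsilon}
\def\ad{\mathop{\rm ad}\nolimits}
\def\op{{\rm op}}
\def\pf{\noindent{\bf Proof.} }
\def\epf{\hfill$\Box$\bigskip}

\begin{document}

\begin{center}
{\Large\bf Coupling and Lyapunov exponents for the Navier--Stokes equation driven by finitely many modes}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}\vspace{5mm}

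\begin{abstract}
We show that all Lyapunov exponents of the two-dimensional Navier--Stokes equation, driven by a hypoelliptic noise on finitely many Fourier modes, are finite and simple, and that they obey Weyl's law. The projective and Grassmann processes are uniquely ergodic. The tool is a coupling by reflection under which two solutions and their tangent frames meet in finite time.
\end{abstract}

\section{Introduction}

Let $H$ be the space of real square integrable functions with mean zero on the torus $\R^2/(2\pi\Z)^2$, which carries the normalized Lebesgue measure. We write $(\cdot,\cdot)$ and $|\cdot|$ for its inner product and norm, and $\|w\|=|\nabla w|$. Our subject is the vorticity equation
\begin{equation}\label{ns}
dw=\big(\nu\Delta w+\tfrac12\Gamma(w,w)\big)dt+Q\,dW,\qquad w(0)=x\in H.
\end{equation}
Here $\nu>0$, $\Gamma(w,v)=-\mathcal Kw\cdot\nabla v-\mathcal Kv\cdot\nabla w$ with $\mathcal K=\nabla^\perp\Delta^{-1}$, and $QW=\sum_{j\in\cZ}q_jW_j$, the $W_j$ being independent Brownian motions. Throughout the paper the noise satisfies the following condition.

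\begin{Hypothesis}\label{hyp}
\begin{enumerate}
\item[]
\item[(i)] $\cZ\subset\Z^2\setminus\{0\}$ is finite and symmetric, generates the group $\Z^2$, and contains two vectors of different lengths.
\item[(ii)] For each pair $\pm j\in\cZ$, the functions $q_j,q_{-j}$ are nonzero multiples of $\cos(j\cdot\xi)$ and $\sin(j\cdot\xi)$.
\end{enumerate}
\end{Hypothesis}

Four Brownian motions suffice. Hairer and Mattingly \cite{HM} proved that \eqref{ns} then has a unique invariant measure $\mu$.

The derivative $J_t$ of $w(t)$ with respect to $x$ is the solution operator of
\begin{equation}\label{lin}
v'=\nu\Delta v+\Gamma(w,v).
\end{equation}
For $t>0$ it is compact, with singular values $s_1(J_t)\ge s_2(J_t)\ge\dots$. When $x$ has law $\mu$, the subadditive ergodic theorem gives the nonrandom almost sure limits
$$
\lambda_m=\lim_{t\to\infty}\frac1t\log s_m(J_t)\in[-\infty,\infty).
$$
These are the Lyapunov exponents, repeated according to multiplicity. We shall prove that, for every $\nu>0$, they are all finite and
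\begin{equation}\label{goal}
\lambda_1>\lambda_2>\lambda_3>\dots,\qquad \lim_{m\to\infty}\frac{\lambda_m}{m}=-\frac{\nu}{\pi}.
\end{equation}
We shall also prove that the process induced on tangent lines, or on tangent $m$-planes, has a unique invariant measure, and that the Furstenberg--Khasminskii formula holds. The full statement is Theorem \ref{main}.

Upper bounds for $\lambda_1+\dots+\lambda_m$ are classical, see \cite{CF}. Lower bounds are harder, because a parabolic equation with time dependent coefficients can have solutions which escape to high frequencies and decay faster than any exponential. Hairer, Punshon-Smith, Rosati and Yoo \cite{HPRY} showed that $\lambda_1>-\infty$ when the noise is nondegenerate and its coefficients follow a power law. For noise of this type, unique ergodicity of the projective process and the formula for $\lambda_1$ were obtained recently by Lian, Liu and Lu \cite{LLL}; see also Punshon-Smith and Rosati \cite{PR}.

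Under Hypothesis \ref{hyp} no high frequency is forced and the solution is analytic in space. In this setting Bedrossian and Punshon-Smith \cite{BP} treated the projective process of the Galerkin approximations. For the equation itself, to our knowledge, the finiteness of $\lambda_1$ and the uniqueness of the projective invariant measure were open. We know of no noise for which \eqref{goal} had been established.

We start from the idea of Da Prato, Debussche and Tubaro \cite{DDT}, who carried the coupling by reflection of \cite{LR} over to equations with space-time white noise. Reflecting the noise in one direction reduces the meeting of two infinite dimensional processes to a one dimensional hitting problem. Here the direction joining two states is not forced, so we reflect in the Cameron--Martin space of $W$. The noise is split into two independent parts. The large part determines a direction, and the small part is reflected in that direction. Repeating this on shrinking time intervals, we make two solutions and two tangent frames meet exactly. This allows us to replace a frame by a random perturbation of itself, which gives the lower bounds. It also rules out the merely measurable invariant structure that a multiple exponent would produce.

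Several other ideas are borrowed. The regularized control and the use of cones come from \cite{HM}, and couplings built from an approximate inverse of the linearization appear in \cite{KNS}. Playing the cost of a control against dissipation on shrinking intervals is the method of Lebeau and Robbiano \cite{LeR}; see \cite{LX} for related observability inequalities in a stochastic setting. Stochastic Taylor expansions were used for H\"ormander's theorem in \cite{KS}, and the diagonal commutators of section 3.1 were used in \cite{BP}. Ledrappier's theorem \cite{Led} was combined with the strong Feller property, for Lagrangian trajectories, in \cite{BBP}.

The coupling is built in section 2 from one inequality for the linearized equation. That inequality is proved in section 3, and the exponents are studied in section 4. Our arguments give no information on the sign of $\lambda_1$.

\section{Construction of the coupling}

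Fix $m\ge1$ and set $\cH=H^{1+m}$. We regard $\rho=(\rho_1,\dots,\rho_m)\in H^m$ as a linear map from $\R^m$ to $H$, put $s(\rho)=\min_{|a|=1}|\rho a|$, and call $\rho$ a frame if $s(\rho)>0$. The process $u(t)=(w(t),\rho(t))$, where $\rho(t)=J_t\rho$, solves
\begin{equation}\label{frame}
du=\big(\nu\Delta u+\tfrac12G(u,u)\big)dt+Q\,dW,\qquad u(0)=u_0 .
\end{equation}
Here $q_j$ is identified with $(q_j,0)$ and
$$
G\big((w,\rho),(w',\rho')\big)=\big(\Gamma(w,w'),\ \Gamma(w,\rho')+\Gamma(w',\rho)\big).
$$
Since the noise is additive, \eqref{frame} can be solved for every continuous path $W$.

Unless otherwise stated, constants $c,C$ depend only on $\nu$ and $Q$. It will be important that \emph{they do not depend on $m$}. In sections 2 and 3, $L$ is any number larger than such a constant, and
$$
\eps=e^{-L},\qquad \tau=L^{-3/4},\qquad R=L^{1/8}.
$$
We write $e_k=e^{ik\cdot\xi}$, and $\Pi_N$ for the projection on the modes $|k|\le N$. We have
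$$
\Gamma(e_k,e_l)=\gamma(k,l)e_{k+l},\qquad \gamma(k,l)=(k_1l_2-k_2l_1)\big(|l|^{-2}-|k|^{-2}\big).
$$
As in \cite{FT}, we use the analytic norms $|u|_r=|e^{r|\nabla|}u|$ and $\|u\|_r=|\nabla u|_r$.

\begin{Lemma}
For $r\ge0$,
\begin{align}
\big|\,|\nabla|^{-3/2}G(u,v)\big|_r&\le C|u|_r|v|_r,\label{G1}\\
|(G(u,v),\Phi)|&\le C\|u\|_r\|v\|_{-r}|\Phi|_r.\label{G2}
\end{align}
\end{Lemma}
\pf The $p$-th Fourier coefficient of $G(u,v)$ has Euclidean norm at most $3\sum_{k+l=p}|\gamma(k,l)||\hat u(k)||\hat v(l)|$. By the triangle inequality in the exponential weights it is enough to estimate this sum for $r=0$.

For \eqref{G1} use $|\gamma(k,l)|\le|k+l|(|k|^{-1}+|l|^{-1})$. The sequence $|\hat u(k)|/|k|$ has $\ell^{6/5}$ norm at most $C|u|$. Moreover $\ell^{6/5}*\ell^2\subset\ell^3$ and $\sum|p|^{-1}a_p^2\le C|a|_{\ell^3}^2$. For \eqref{G2} use $|\gamma(k,l)|\le|l|/|k|+|k|/|l|$ and $\sum|\hat u(k)|/|k|\le C\|u\|$. \epf

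Let $\cJ_{s,t}$ be the evolution operator of $v'=\nu\Delta v+G(u,v)$ in $\cH$, and set
$$
\cA h=\int_0^\tau\cJ_{s,\tau}Qh(s)\,ds,\qquad h\in L^2(0,\tau;\R^{\cZ}).
$$
The derivative of $u(\tau)$ with respect to $(u_0,W)$, in the direction $(v,\int_0^\cdot h)$, is $\cJ_{0,\tau}v+\cA h$. We write $|W|_\infty=\sup_{[0,\tau]}|W|$.

\begin{Lemma}\label{local}
On the set $|u_0|\le2R$, $|W|_\infty\le2$ we have
$$
|u(t)|_{\sqrt t}\le CR,\qquad |\cJ_{s,t}|_\op\le2,\qquad 0\le s\le t\le\tau,
$$
and the first two derivatives of $(u_0,W)\mapsto u\in C([0,\tau];\cH)$ are bounded by $C$.
\end{Lemma}
\pf The mild form of \eqref{frame} is $u=y+\frac12\mathcal B(u,u)$, where
\begin{align*}
y(t)&=e^{\nu t\Delta}u_0+QW(t)+\nu\int_0^t\Delta e^{\nu(t-s)\Delta}QW(s)\,ds,\\
\mathcal B(u,v)(t)&=\int_0^te^{\nu(t-s)\Delta}G(u(s),v(s))\,ds .
\end{align*}
We have $\sqrt t-\sqrt s\le\sqrt{t-s}$ and $|k|^{3/2}e^{|k|\sqrt t-\nu t|k|^2}\le Ct^{-3/4}$. By \eqref{G1}, $\mathcal B$ has norm at most $C\tau^{1/4}$ for each of the norms $\sup_t|u(t)|$ and $\sup_t|u(t)|_{\sqrt t}$. Both norms of $y$ are at most $CR$, and $R\tau^{1/4}=L^{-1/16}$ is small. The contraction principle gives the bounds on $u$ and $\cJ_{s,t}$. Finally, $Du=(1-\mathcal B(u,\cdot))^{-1}Dy$ and $D^2u=(1-\mathcal B(u,\cdot))^{-1}\mathcal B(Du,Du)$. \epf

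The construction rests on the inequality
\begin{equation}\label{basic}
|\cJ_{0,\tau}^*\Psi|^2\le\eps^{-4}|\cA^*\Psi|_{L^2}^2+\eps^2|\Psi|^2\qquad\mbox{for all }\Psi\in\cH .
\end{equation}
The next result is proved in section 3.

\begin{Proposition}\label{obs}
Let $|u_0|\le R$. With probability at least $1-L^5e^{-L}$, the conditions
\begin{equation}\label{good}
|W|_\infty\le1,\qquad \inf_{t\le\tau}s(\rho(t))\ge\tfrac12e^{-\sqrt L}
\end{equation}
imply \eqref{basic}.
\end{Proposition}

We need the coupling by reflection in the following form.

\begin{Lemma}\label{refl}
For $h\in L^2(0,\tau;\R^{\cZ})$ there are Wiener processes $B,B'$ on $[0,\tau]$, depending measurably on $h$, such that $\P(B'\ne B+\int_0^\cdot h)\le|h|_{L^2}$.
\end{Lemma}
\pf Let $a=|h|_{L^2}>0$ and $e=h/a$. Take a Wiener process $V$ and an independent real Brownian motion $\beta$, which runs in an auxiliary time. Set $\beta'=-\beta$ until $\beta$ first hits $-a/2$, and $\beta'=\beta+a$ afterwards. Then $\beta'$ is a Brownian motion. Define
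$$
B=V+\Big(\beta(1)-\int_0^\tau e\cdot dV\Big)\int_0^\cdot e,
$$
and define $B'$ in the same way with $\beta'(1)$. In each case one Gaussian coordinate of $V$ has been replaced by an independent standard normal variable, so $B$ and $B'$ are Wiener processes. Their difference is $\int_0^\cdot h$ if the hitting time is at most $1$. By the reflection principle this fails with probability $\P(|\beta(1)|<a/2)\le a$. \epf

Below, $u=(w,\rho)$ is the solution with data $(u_0,W)$, and $u'$ is the solution with data $(u_0',W')$.

\begin{Lemma}\label{step}
Let $|u_0|\le R$ and $|u_0'-u_0|\le\eps^8$. There are Wiener processes $W,W'$ on $[0,\tau]$, depending measurably on $(u_0,u_0')$, such that outside an event of probability at most $e^{-\sqrt L}$,
$$
\inf_{t\le\tau}s(\rho(t))\ge e^{-\sqrt L}\quad\Longrightarrow\quad|u'(\tau)-u(\tau)|\le\eps^{17/2}.
$$
\end{Lemma}
\pf Take a Wiener process $W^0$, and compute $\cJ=\cJ_{0,\tau}$ and $\cA$ along the solution with data $(u_0,W^0)$. Set $v=u_0'-u_0$ and $\mathcal M=\cA\cA^*+\eps^6$. If \eqref{basic} holds, let $h=-\cA^*\mathcal M^{-1}\cJ v$; otherwise let $h=0$. Inequality \eqref{basic} says that $|\mathcal M^{-1/2}\cJ|_\op\le\eps^{-2}$. So in the first case
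\begin{equation}\label{control}
|h|_{L^2}\le\eps^6,\qquad |\cJ v+\cA h|=\eps^6|\mathcal M^{-1}\cJ v|\le\eps^9 .
\end{equation}
Let $\kappa=\eps^4$. Conditionally on $W^0$, apply Lemma \ref{refl} to $h/\kappa$. Each of $B,B'$ is then a Wiener process independent of $W^0$. Hence
$$
W=\sqrt{1-\kappa^2}\,W^0+\kappa B,\qquad W'=\sqrt{1-\kappa^2}\,W^0+\kappa B'
$$
are Wiener processes, and $W'=W+\int_0^\cdot h$ with probability at least $1-\eps^2$.

Discard the event on which this identity fails, the events $|W^0|_\infty>1$ and $|B|_\infty>1$, and the exceptional event of Proposition \ref{obs} for $W^0$. Their total probability is at most $\eps^2+Ce^{-c/\tau}+L^5e^{-L}\le e^{-\sqrt L}$. On what remains, $|W-W^0|_\infty\le2\kappa$.

Suppose that $s(\rho(t))\ge e^{-\sqrt L}$ on $[0,\tau]$. By Lemma \ref{local} the solution driven by $W^0$ satisfies \eqref{good}, so \eqref{control} holds. The bound on the second derivative in the same lemma gives
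$$
|u'(\tau)-u(\tau)|\le|\cJ v+\cA h|+C(\kappa+\eps^6)\eps^6\le2\eps^9 .
$$
\epf

Define
$$
L_i=\big(\tfrac{17}{16}\big)^iL,\qquad T_L=\sum_{i\ge0}L_i^{-3/4}=CL^{-3/4},
$$
$$
\sigma_L=\inf\big\{t\ge0:\ |u(t)|>L^{1/8}\ \mbox{ or }\ s(\rho(t))<e^{-\sqrt L}\big\}.
$$

\begin{Proposition}\label{couple}
Let $|u_0'-u_0|\le e^{-8L}$. There are Wiener processes $W,W'$ on $[0,\infty)$, depending measurably on $(u_0,u_0')$, such that
$$
\P\big(u(t)=u'(t)\mbox{ for all }t\ge T_L\big)\ge1-2e^{-\sqrt L}-\P(\sigma_L\le T_L).
$$
For fixed $u_0=(x,\rho)$ with $s(\rho)>0$, the right hand side tends to $1$ as $L\to\infty$.
\end{Proposition}
\pf Let $t_0=0$ and $t_{i+1}=t_i+L_i^{-3/4}$. If $u(t_i),u'(t_i)$ satisfy the assumptions of Lemma \ref{step} with parameter $L_i$, use that lemma for the increments of $W,W'$ on $[t_i,t_{i+1}]$. Otherwise, and also after $T_L$, give them the same fresh Brownian increments. Conditionally on the previous steps each new piece is a Wiener process, so $W$ and $W'$ are Wiener processes.

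Suppose that $\sigma_L>T_L$ and that no exceptional event occurs. By induction $|u'(t_i)-u(t_i)|\le e^{-8L_i}$ for all $i$. By continuity $u(T_L)=u'(T_L)$, and the solutions agree from then on. The exceptional events have total probability at most $\sum_ie^{-\sqrt{L_i}}\le2e^{-\sqrt L}$. The last assertion follows from the continuity of $u$ at $t=0$. \epf

\section{The observability inequality}

In this section we prove Proposition \ref{obs}. The reason behind it is that a frequency $N$ can be observed at a cost which is about exponential in $N$, whereas it is damped at rate $N^2$. We set
$$
M=L^2,\qquad N=L^{9/10},\qquad r=\tfrac14\sqrt\tau,\qquad n=\lceil4\sqrt L\,\rceil .
$$
Notice that $rN=\frac14L^{21/40}$ is much larger than $n\log L$.

We first study a cut--off equation. For polynomial vector fields on $\Pi_MH$ let $[X,Y]=DY\,X-DX\,Y$. The lift of $Y$ to $\Pi_M\cH$ is $Y^\sharp(w,\rho)=(Y(w),DY(w)\rho)$, and lifting commutes with brackets. Spaces are complexified when needed, and $(\cdot,\cdot)$ is extended bilinearly. Let
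$$
f(w)=\nu\Delta w+\tfrac12\Pi_M\Gamma(w,w),\qquad F=f^\sharp,
$$
and consider in $(\Pi_M\cH)^2$ the system
\begin{equation}\label{cut}
d\bar u=F(\bar u)\,dt+Q\,dW,\qquad \bar\Phi'=-DF(\bar u)^*\bar\Phi .
\end{equation}
Its solutions are global, by the energy estimate for $\bar w$ and linearity in the other variables. By \eqref{G1},
\begin{equation}\label{DF}
|DF(u)|_\op\le CL^4\qquad\mbox{for complex $u$ with }|u|\le4L .
\end{equation}
Let $\cU$ be the set of real $u=(w,\rho)\in\Pi_M\cH$ such that
\begin{equation}\label{U}
\sum_ke^{r\min(|k|,N)}|\hat u(k)|\le L,\qquad s(\rho)\ge\tfrac14e^{-\sqrt L}.
\end{equation}
Every $u\in\cU$ satisfies
\begin{equation}\label{U2}
|u|\le L,\qquad|(1-\Pi_N)u|\le Le^{-rN},\qquad s(\Pi_N\rho)\ge\tfrac18e^{-\sqrt L}.
\end{equation}
In particular $\cU$ is empty unless $m\le L^2$.

\subsection{Brackets for the cut--off equation}

In the first lemma there is no cut--off, and operators act on trigonometric polynomials with mean zero. Let $\Gamma_k=\Gamma(e_k,\cdot)$. Let $E_{p,l}$ send $e_l$ to $e_p$ and the other modes to zero.

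\begin{Lemma}\label{units}
Let $0<|p|,|l|\le N$. There is a linear combination $A$ of iterated commutators of $\Delta$ and the $\Gamma_k$ such that
$$
|(A-E_{p,l})\Pi_N|_\op\le L^C2^{-n}.
$$
The moduli of the coefficients add up to at most $L^{Cn}$. Each commutator has at most $Cn$ factors, at least one of them is a $\Gamma_k$, and the sum of $|k|$ over its factors is at most $CN$.
\end{Lemma}
\pf {\it Step 1: a finite matrix.} Take $k=(1,0)$. The operator $T=[\Gamma_k,\Gamma_{-k}]$ is diagonal. Its entry at $a\in\Z^2\setminus\{0\}$ is zero if $a_2=0$, and otherwise it is
$$
d(a)=a_2^2\,(1-|a|^{-2})\big(|a-k|^{-2}-|a+k|^{-2}\big)=O(|a|^{-1}).
$$
Thus $\ad T$ multiplies $E_{a+k,a}$ by $\chi(a)=d(a+k)-d(a)$, which tends to zero at infinity. At $l_0=(0,2)$ we have $\chi(l_0)=2/5$ and $\gamma(k,l_0)\ne0$.

Choose a polynomial $P$ which equals $1$ at $2/5$ and vanishes at the finitely many other values of $\chi$ of modulus larger than $1/5$. Let $S$ be the finite set on which $\chi=2/5$, and put
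$$
A_n=(\tfrac52\ad T)^nP(\ad T)\Gamma_k,\qquad A_\infty=\sum_{a\in S}\gamma(k,a)E_{a+k,a}.
$$
Then $A_n-A_\infty$ is a weighted shift by $k$, whose weight at $a$ is at most $C|a|2^{-n}$ in modulus.

{\it Step 2: one matrix unit.} Omitting terms with a zero index, we have
\begin{equation}\label{comm}
[\Gamma_j,E_{b,a}]=\gamma(j,b)E_{b+j,a}-\gamma(j,a-j)E_{b,a-j},
\end{equation}
and $[\Delta,E_{b,a}]=(|a|^2-|b|^2)E_{b,a}$. Choose $j$ such that $\gamma(j,l_0+k)\ne0$ and
$$
(k+j)\cdot(a-l_0)\ne0\quad(a\in S\setminus\{l_0\}),\qquad (k+j)\cdot(a-j-l_0)\ne0\quad(a\in S).
$$
This only excludes the zeros of a nonzero polynomial in $j$. Put $p_0=l_0+k+j$. The finite matrix $[\Gamma_j,A_\infty]$ contains $E_{p_0,l_0}$ with a nonzero coefficient, and none of its other terms has the same eigenvalue for $\ad\Delta$. A fixed polynomial in $\ad\Delta$ therefore extracts $E_{p_0,l_0}$.

{\it Step 3: all matrix units.} The eigenvalues of $\ad\Delta$ on the two terms of \eqref{comm} differ by $2j\cdot(j+b-a)$. If this number is not zero, one more commutator separates them. So we can pass from $E_{b,a}$
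\begin{align*}
&\mbox{to }E_{b',a}\quad\mbox{if }\ \gamma(b'-b,b)\ne0\ \mbox{ and }\ (b'-b)\cdot(b'-a)\ne0,\\
&\mbox{to }E_{b,a'}\quad\mbox{if }\ \gamma(a-a',a')\ne0\ \mbox{ and }\ (a-a')\cdot(b-a')\ne0 .
\end{align*}
For $p\ne l$ with $0<|p|,|l|\le2N$, use the four moves
$$
(p_0,l_0)\to(b,l_0)\to(b,a)\to(p,a)\to(p,l).
$$
They are allowed unless $(a,b)$ is a zero of a nonzero polynomial of bounded degree. Hence $(a,b)$ can be taken in a fixed finite box. The numbers by which we divide have modulus at least $L^{-C}$. For $p=l$, take $N<|l'|\le2N$ and use $[E_{p,l'},E_{l',p}]=E_{p,p}-E_{l',l'}$, which agrees with $E_{p,p}$ on the range of $\Pi_N$.

Steps 2 and 3 involve a bounded number of operations. Perform them on $A_n$ in place of $A_\infty$, and call the result $A$. The error is a weighted shift whose weight at $a$ is at most $(L|a|)^C2^{-n}$. The bounds on factors and coefficients follow from the construction, since $n\le N$. \epf

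Let $\fL(i)$ be the set of complex linear combinations of iterated brackets of $f$ and the $q_j$ with the following properties: each bracket has at most $i$ factors, at least one factor is a $q_j$, and the moduli of the coefficients add up to at most $L^i$. Then $[\fL(i),\fL(i')]\subset\fL(i+i')$ and $[f,\fL(i)]\subset\fL(i+1)$.

\begin{Lemma}\label{horm}
Let $u\in\cU$ and $\Phi\in\Pi_M\cH$, with $|\Phi|=1$ and $|\Pi_N\Phi|\ge\frac14$. There is $Y\in\fL(CN)$ such that $|(\Phi,Y^\sharp(u))|\ge e^{-2\sqrt L}$.
\end{Lemma}
\pf {\it Step 1: constant fields.} Call a step $l\to l+j$, with $j\in\cZ$, admissible if $\gamma(j,l)\ne0$. In that case $|\gamma(j,l)|\ge c$. By \cite[Proposition 4.4]{HM}, under Hypothesis \ref{hyp} every $k\ne0$ can be reached from $\cZ$ by admissible steps.

We claim that $C|k|$ steps suffice. Fix independent $j_1,j_2\in\cZ$ and write $k=aj_1+bj_2$ with real $a,b$, say $|a|\ge|b|$. For large $|k|$, the steps between $k$ and $k\pm j_i$ are admissible in both directions when $k$ is not parallel to $j_i$. If $b\ne0$, one step along $\pm j_1$ lowers $|a|+|b|$ by one. If $b=0$, a step along $j_2$ followed by two steps along $\pm j_1$ does so. Thus $k$ is joined to a fixed finite set in $C|k|$ steps, which proves the claim.

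We have $[e_j,[e_l,f]]=\gamma(j,l)e_{j+l}$ as long as the frequencies are at most $M$. Also $\Pi_M\Gamma_kw=[e_k,f](w)+\nu|k|^2e_k$. Therefore, for $|k|\le L$, the constant field $e_k$ and the linear field $\Pi_M\Gamma_k$ belong to $\fL(C|k|)$.

Write $\Phi=(\phi_0,\phi_1,\dots,\phi_m)$. If $|\Pi_N\phi_0|\ge\frac18$, some $Y=e_k$ with $|k|\le N$ has the required property. We may thus assume that $|\Pi_N(\phi_1,\dots,\phi_m)|\ge\frac18$.

{\it Step 2: a field at the origin.} By \eqref{U2}, the matrix with entries
$$
c_{p,l}=\sum_{i=1}^m(\phi_i,E_{p,l}\rho_i)=\sum_{i=1}^m(\phi_i,e_p)\hat\rho_i(l),\qquad 0<|p|,|l|\le N,
$$
has Hilbert--Schmidt norm at least $e^{-\sqrt L}/64$. Choose $p,l$ with $|c_{p,l}|\ge L^{-2}e^{-\sqrt L}$, and take $A$ from Lemma \ref{units}. Let $A^M$ be the same expression formed with the operators cut off to $\Pi_MH$. Then $|A^M|_\op\le L^{Cn}$. Since frequencies are shifted by at most $CN$, we also have $A^M\Pi_N=A\Pi_N$. Hence
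\begin{equation}\label{AM}
|A^M\rho-E_{p,l}\rho|\le L^C2^{-n}+L^{Cn}e^{-rN}.
\end{equation}
The fields $f/\nu$ and $\Pi_M\Gamma_k$ vanish at $0$, where their derivatives are $\Delta$ and $\Pi_M\Gamma_k$. For fields vanishing at $0$, the derivative at $0$ of a bracket is minus the commutator of the derivatives. Substituting these fields in $A$ and adjusting signs, we obtain $X\in\fL(CN)$ with
$$
X(0)=0,\qquad DX(0)=A^M.
$$
The degree of $X$ is at most $Cn$. By Cauchy's estimate, losing one unit of radius per bracket, $|X|\le L^{Cn}$ on the complex ball of radius $3L$. All derivatives of $X$ at $w$ are then bounded by $L^{Cn}$ as well.

{\it Step 3: translation to $w$.} Since $[e_k,X]$ is the derivative of $X$ along $e_k$, Taylor's formula reads
$$
X(\cdot-w)=\sum_{i\le Cn}\frac{(-1)^i}{i!}\sum_{k_1,\dots,k_i}\hat w(k_1)\cdots\hat w(k_i)\,\ad e_{k_1}\cdots\ad e_{k_i}X .
$$
Let $Y$ be the sum of the terms with $|k_1|+\dots+|k_i|\le N$. Then $Y\in\fL(CN)$. In every other term $\sum_a\min(|k_a|,N)\ge N$. By \eqref{U}, the sum of those terms and its derivative are at most $L^{Cn}e^{-rN}$ at $w$. Thus $Y^\sharp(u)$ is within $L^{Cn}e^{-rN}$ of $(0,A^M\rho)$. Together with \eqref{AM} this gives $|(\Phi,Y^\sharp(u))-c_{p,l}|\le e^{-2\sqrt L}$, which is enough. \epf

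\subsection{Observation of the cut--off equation}

Set $D=\lfloor L^{19/20}\rfloor$ and $\delta=L^{-16}$. We use the inequality of Carbery and Wright \cite[Theorem 8]{CW}: a polynomial $Z$ of degree at most $i$ in a standard Gaussian vector satisfies
\begin{equation}\label{CW}
\P\big(|Z|<a\,\E|Z|\big)\le C\,i\,a^{1/i},\qquad a>0,
\end{equation}
with an absolute constant $C$. By conditioning on finitely many coordinates and passing to the limit, \eqref{CW} extends to sums of Wiener chaoses of order at most $i$.

\begin{Lemma}\label{trial}
If the initial datum of \eqref{cut} satisfies the assumptions of Lemma \ref{horm}, then
$$
\P\big(|Q^*\bar\Phi|_{L^2(0,\delta)}\ge L^{-D}\big)\ge\tfrac12 .
$$
\end{Lemma}
\pf Write $\zeta=(\bar u,\bar\Phi)$. Let $V$ be differentiation along the drift of \eqref{cut}, let $\cL_j$ be differentiation in $\bar u$ along $q_j$, and let $\cL_0=V+\frac12\sum_j\cL_j^2$. For a word $\alpha=(\alpha_1,\dots,\alpha_i)$ in the letters $\cZ\cup\{0\}$, put $|\alpha|=i$ and $\cL_\alpha=\cL_{\alpha_1}\cdots\cL_{\alpha_i}$.

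{\it Step 1: a large coefficient.} The functions $g_Y(u,\Phi)=(\Phi,Y^\sharp(u))$ satisfy
$$
Vg_Y=g_{[f,Y]},\qquad \cL_jg_Y=g_{[q_j,Y]} .
$$
By the Jacobi identity, a bracket with $i$ factors, one of which is $q_j$, is a signed sum of at most $2^i$ terms $\ad X_1\cdots\ad X_{i-1}q_j$, where each $X_a$ is $f$ or one of the $q_{j'}$. Lemma \ref{horm} therefore provides $g=g_{q_j}$ and a word $\beta$ such that
\begin{equation}\label{word}
|\beta|\le CN<D,\qquad|\cL_\beta g(\zeta(0))|\ge L^{-CN}.
\end{equation}
Notice that $g(\zeta)$ is a component of $Q^*\bar\Phi$.

{\it Step 2: Taylor expansion.} With $W_0(t)=t$, define
$$
I_\alpha(t)=\int_{0<t_1<\dots<t_i<t}dW_{\alpha_1}(t_1)\cdots dW_{\alpha_i}(t_i),\qquad
P(t)=\sum_{|\alpha|<D}\cL_\alpha g(\zeta(0))\,I_\alpha(t).
$$
By \eqref{DF}, the drift is at most $CL^5$ on the complex ball of radius $4L$. Cauchy's estimate gives $|\cL_\alpha g|\le(CL^5)^{D+1}$ on the ball of radius $2L$ when $|\alpha|=D$. With probability tending to $1$ as $L\to\infty$, $\zeta$ stays in that ball until time $\delta$.

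On this event, repeated use of It\^o's formula gives $g(\zeta(t))=P(t)+\mathcal R(t)$. Here $\mathcal R$ is the sum over $|\alpha|=D$ of the iterated integrals with innermost integrand $\cL_\alpha g(\zeta)$, the process $\zeta$ being stopped on leaving the ball. Each integration gains a factor $\sqrt\delta=L^{-8}$ in mean square. Hence
\begin{equation}\label{rem}
\sup_{t\le\delta}\big(\E\mathcal R(t)^2\big)^{1/2}\le(CL^5)^{D+1}L^{-8D}\le L^{-2D}.
\end{equation}

{\it Step 3: the size of $P$.} Let $j_1,\dots,j_s$ be the nonzero letters of $\beta$. Consider the words $\alpha$ with the same sequence of nonzero letters, and let $n_0,\dots,n_s$ be the lengths of their blocks of zeros. Then $I_\alpha(t)$ is the iterated integral against $dW_{j_1}(t_1)\cdots dW_{j_s}(t_s)$ of the kernel $\prod_ay_a^{n_a}/n_a!$, where $y_a=t_{a+1}-t_a$, $t_0=0$ and $t_{s+1}=t$.

Let $p(y_0,\dots,y_s)$ be the sum of these kernels over $|\alpha|<D$, with coefficients $\cL_\alpha g(\zeta(0))$. Integrals with different sequences of nonzero letters are orthogonal. So, with $b=\delta/L=L^{-17}$,
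$$
\E\int_0^\delta P(t)^2dt\ge\int_{[0,b]^{s+1}}p(y)^2dy .
$$
A polynomial $\varphi$ of one variable and of degree less than $D$ satisfies
$$
|\varphi^{(i)}(0)|\le(2D^2/b)^i\sup_{[0,b]}|\varphi|\le(2D^2/b)^iDb^{-1/2}|\varphi|_{L^2(0,b)}\le L^{19(i+1)}|\varphi|_{L^2(0,b)},
$$
by Markov's inequality and expansion in Legendre polynomials. Applying this in each variable gives $|\cL_\beta g(\zeta(0))|\le L^{19(|\beta|+1)}|p|_{L^2}$.

By \eqref{word}, the variable $Z=\int_0^\delta P^2dt$ thus has $\E Z\ge L^{-CN}$. It is a sum of chaoses of order at most $2D$. By \eqref{CW}, with probability at least $3/4$,
$$
Z\ge(CD)^{-2D}L^{-CN}\ge4L^{-2D}.
$$
We conclude by \eqref{rem} and Chebyshev's inequality. \epf

The adjoint of \eqref{frame} depends on the future of the noise. We therefore need an estimate which holds for all initial values of $\bar\Phi$ at once.

\begin{Lemma}\label{window}
Fix $\bar u(0)$. Outside an event of probability at most $e^{-L}$ the following holds. If $\bar u(t)\in\cU$ for all $t\le L^{-5}$, then every solution $\bar\Phi$ with $|\Pi_N\bar\Phi(0)|\ge\frac13|\bar\Phi(0)|$ satisfies
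$$
|Q^*\bar\Phi|_{L^2(0,L^{-5})}\ge e^{-L/2}|\bar\Phi(0)| .
$$
\end{Lemma}
\pf As long as $\bar u$ stays in $\cU$ and $t\le L^{-5}$, \eqref{DF} gives
\begin{equation}\label{slow}
|\bar\Phi(t)-\bar\Phi(0)|\le CL^{-1}|\bar\Phi(0)| .
\end{equation}
First fix a unit vector $\bar\Phi(0)$ with $|\Pi_N\bar\Phi(0)|\ge\frac13$. By \eqref{slow} and the Markov property, Lemma \ref{trial} applies, after normalization, on each of $\lfloor L^{11}\rfloor$ consecutive intervals of length $\delta$, unless $\bar u$ has already left $\cU$. So the probability that $\bar u$ stays in $\cU$ and $|Q^*\bar\Phi|_{L^2(0,L^{-5})}<\frac12L^{-D}$ is at most $2^{-\lfloor L^{11}\rfloor}$.

We may assume that $m\le L^2$, so that $\dim\Pi_M\cH\le CL^6$. The set of unit vectors under consideration then has an $e^{-L}$-net with at most $e^{CL^7}$ points, and we take a union bound over this net. By \eqref{slow}, the linear map $\bar\Phi(0)\mapsto Q^*\bar\Phi$ has norm at most $C$. Since $\frac12L^{-D}-Ce^{-L}\ge e^{-L/2}$, the lemma follows. \epf

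\subsection{Removal of the cut--off}

We now prove Proposition \ref{obs}. For each time $s_i=\tau/4+iL^{-5}$ in $[\tau/4,\tau/2]$, start the first equation of \eqref{cut} from $\Pi_Mu(s_i)$ and drive it by the later increments of $W$. Discard the exceptional events of Lemma \ref{window}. There are at most $L^5$ of them. The rest of the argument is deterministic.

Assume \eqref{good}, let $|\Psi|=1$, and put $\Phi(s)=\cJ_{s,\tau}^*\Psi$. Then $\cA^*\Psi=Q^*\Phi$, $|\Phi|\le2$, and
\begin{equation}\label{adj}
-\frac d{ds}(\Phi,v)=(\Phi,\nu\Delta v+G(u,v))
\end{equation}
for smooth $v$. There is nothing to prove if $|\Phi(0)|\le\eps$. Otherwise $|\Phi(s)|\ge\eps/2$ for all $s$, because $\Phi(0)=\cJ_{0,s}^*\Phi(s)$.

On $[\tau/4,\tau]$, Lemma \ref{local} gives $|u|_{2r}\le CR$, hence $\|u\|_r\le CR\tau^{-1/2}$. By \eqref{G2},
\begin{equation}\label{energy}
-\frac d{ds}|\Phi|_{a(s)}^2\le-\nu\|\Phi\|_{a(s)}^2+CR^2\tau^{-1}|\Phi|_{a(s)}^2
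\end{equation}
on this interval, both for $a(s)=0$ and for $a(s)=(\tau-s)/(4\sqrt\tau)$. As usual, this computation is justified on Galerkin approximations. The second choice gives $|\Phi(s)|_{r/4}\le e^{CR^2}$ on $[\tau/4,3\tau/4]$. Since $rM=\frac14L^{13/8}$, on that interval
\begin{equation}\label{tails}
\|(1-\Pi_M)u\|+\|(1-\Pi_M)\Phi\|\le e^{-L^{8/5}} .
\end{equation}

The first choice shows that $|\Pi_N\Phi(s_*)|\ge\frac12|\Phi(s_*)|$ for some $s_*\in[\tau/4,\tau/2]$. Otherwise we would have $\|\Phi\|^2\ge\frac34N^2|\Phi|^2$ on that interval. As $N^2\tau=L^{21/20}$, \eqref{energy} would then give
$$
|\Phi(\tau/4)|^2\le4\exp\big(-\tfrac3{16}\nu N^2\tau+CR^2\big)<\eps^2/4 .
$$

Choose $i$ with $s_*\in[s_i,s_i+L^{-5}]$. On this interval let $(\bar u,\bar\Phi)$ solve \eqref{cut}, starting from $(\Pi_Mu(s_i),\Pi_M\Phi(s_i))$. By \eqref{G2}, \eqref{adj} and \eqref{tails}, the pair $(\Pi_Mu,\Pi_M\Phi)$ solves the same system up to an error $L^Ce^{-L^{8/5}}$ in the drift. By \eqref{G1} the drift has Lipschitz constant $CL^4$ on the ball of radius $L$. Gronwall's lemma yields
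$$
|u-\bar u|+|\Phi-\bar\Phi|\le e^{-L^{3/2}}\qquad\mbox{on }[s_i,s_i+L^{-5}].
$$
Since $\sum_ke^{r|k|}|\hat u(k)|\le CR/r\le C\sqrt L$, it follows from \eqref{good} that $\bar u$ stays in $\cU$. By \eqref{slow} and the choice of $s_*$, we have $|\bar\Phi(s_i)|\ge\eps/3$ and $|\Pi_N\bar\Phi(s_i)|\ge\frac13|\bar\Phi(s_i)|$. Lemma \ref{window} now gives
$$
|\cA^*\Psi|_{L^2}\ge\tfrac13\eps^{3/2}-Ce^{-L^{3/2}}\ge2\eps^2\ge\eps^2|\Phi(0)| .
$$
This proves \eqref{basic}. \epf

\section{Lyapunov exponents}

Let $\mathbb G_m$ be the Grassmannian of $m$-dimensional subspaces of $H$. We shall see that $J_t$ is injective. Thus $(w(t),E_t)$, with $E_t=J_tE$, is a Feller process on $H\times\mathbb G_m$. If $v_1,\dots,v_m$ is an orthonormal basis of $E$, we set
$$
\det(J_t|E)=|J_tv_1\wedge\dots\wedge J_tv_m|
$$
and, when $x$ and the $v_i$ belong to $H^1$,
$$
\Theta(x,E)=\sum_{i=1}^m\big(-\nu\|v_i\|^2+(\Gamma(x,v_i),v_i)\big).
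$$

\begin{Theorem}\label{main}
Assume Hypothesis \ref{hyp} and let $\nu>0$.
\begin{itemize}
\item[i)] All the exponents are finite, $\lambda_m>\lambda_{m+1}$ for every $m$, and $\lambda_m/m\to-\nu/\pi$.
\item[ii)] For every $m$, every $x\in H$ and every $E\in\mathbb G_m$, almost surely
$$
\lim_{t\to\infty}\frac1t\log\det(J_t|E)=\lambda_1+\dots+\lambda_m .
$$
\item[iii)] The process $(w(t),E_t)$ has a unique invariant probability measure $\mu_m$. The function $\Theta$ is $\mu_m$-integrable and
$$
\lambda_1+\dots+\lambda_m=\int\Theta\,d\mu_m .
$$
\end{itemize}
\end{Theorem}

After some a priori estimates, we use the coupling three times: for the lower bound in section 4.2, for ii) in section 4.3, and for simplicity in section 4.4.

We write $\Sigma_m=\lambda_1+\dots+\lambda_m$. The eigenvalues of $-\Delta$ on $H$ are denoted by $1=\alpha_1\le\alpha_2\le\dots$, so that $\alpha_m\sim m/\pi$. The span of the first $m$ eigenfunctions is denoted by $E^*$.

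\subsection{A priori estimates}

Let $I(s,t)=\sup_{[s,t]}|w|^2+\int_s^t\|w\|^2$. By \cite[Lemma 4.10]{HM} there is $\eta>0$ such that
\begin{equation}\label{mom}
\E\,e^{\eta I(s,s+1)}\le C\exp\big(Ce^{-\nu s}|x|^2\big),\qquad s\ge0 .
\end{equation}
Letting $s\to\infty$, we see that the left hand side is also finite when $x$ has law $\mu$.

The frequency of $v\ne0$ is $\fn(v)=\|v\|/|v|\ge1$, and that of a subspace is $\fn(E)=\sup_{v\in E\setminus\{0\}}\fn(v)$. We have $\fn(E)^2\ge\alpha_m=\fn(E^*)^2$ on $\mathbb G_m$, and the sets $\{\fn\le c\}$ are compact in $\mathbb G_m$. The next lemma is the classical argument for backward uniqueness, see \cite{BT}.

\begin{Lemma}
A nonzero solution of \eqref{lin} never vanishes, and for $s\le t$
\begin{gather}
\fn(v(t))\le\Big(\fn(v(s))+C\int_s^t\|w\|^2\Big)e^{C\sqrt{t-s}\,I(s,t)},\label{freq}\\
\Big|\frac d{dt}\log|v|+\nu\,\fn(v)^2\Big|\le C\|w\|\,\fn(v)^{1/2}\le\frac\nu2\,\fn(v)^2+C\|w\|^{4/3}.\label{rate}
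\end{gather}
\end{Lemma}
\pf We argue on an interval on which $v\ne0$. Agmon's inequality gives $|\mathcal Kv|_{L^\infty}^2\le C|v|\|v\|$. Since $(\mathcal Kw\cdot\nabla v,v)=0$, this implies \eqref{rate}. With $\fn=\fn(v)$ and $z=(-\Delta-\fn^2)v$, we have
$$
\frac12\frac d{dt}\fn^2=\frac{-\nu|z|^2+(\Gamma(w,v),z)}{|v|^2}\le\frac{|\Gamma(w,v)|^2}{4\nu|v|^2}\le C|w|\|w\|\,\fn^2+C\|w\|^2\,\fn .
$$
Gronwall's lemma gives \eqref{freq}. The frequency is finite at small positive times. The two estimates then prevent $\log|v|$ from reaching $-\infty$ in finite time. \epf

By \eqref{rate}, the evolution operator of \eqref{lin} from $s$ to $t$ has norm at most $\exp(C\int_s^t\|w\|^{4/3})$. Together with \eqref{mom}, this gives the integrability needed in the ergodic theorems. It also allows us to pass from limits along multiples of a fixed time to limits as $t\to\infty$.

For a time step $\theta\le1$, and with the constant $C\ge1$ of \eqref{freq}, define
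$$
K=\Big(1+C\int_0^\theta\|w\|^2\Big)e^{C\sqrt\theta\,I(0,\theta)},\qquad
X(E)=\sup_{v\in E\setminus\{0\}}\log^+\frac{|v|}{|J_\theta v|}.
$$
From now on $\theta$ is so small that \eqref{mom} bounds the moment of order $24$ of $K$ and of its time shifts. We have $\fn(v(t))\le K\fn(v(s))$ for $s\le t\le\theta$. Integrating \eqref{rate} therefore gives
\begin{gather}
X(E)\le\nu\theta K^2\fn(E)^2+CK^2\fn(E)^{1/2},\label{Xup}\\
\fn(E_\theta)^2\le C\theta^{-1}K^2\big(X(E)+K\big).\label{nup}
\end{gather}

\subsection{Lower bound for the exponents}

The coupling lowers the power $2$ of $\fn(E)$ in \eqref{Xup} to $5/3$. We write $[\,\cdot\,]_q$ for the norm of $L^q(\P)$.

\begin{Lemma}\label{gain}
There is $C_\theta$, independent of $m$, such that for $x\in H$, $E\in\mathbb G_m$ and $1\le q\le3$,
$$
[X(E)]_q\le[X(E^*)]_q+C_\theta\big([K^2]_6+|x|^{10}+\fn(E)^{5/3}\big).
$$
\end{Lemma}
\pf Assume that $\fn(E)<\infty$. Set $L=L_\theta+|x|^{10}+\fn(E)^{5/3}$, where $L_\theta$ is a large constant, chosen in particular so that $T_L\le\theta$. Then $\fn(E)\le L^{3/5}$ and $m\le CL^{6/5}$. Let $\sqrt m\,\rho$ and $\rho^*$ be orthonormal bases of $E$ and $E^*$. Let $\Xi$ be an $m\times m$ matrix with independent entries, uniform on $[-1,1]$, and set
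$$
\rho'=\rho+e^{-9L}\rho^*\Xi .
$$
Conditionally on $\Xi$, apply Proposition \ref{couple} to $(x,\rho)$ and $(x,\rho')$. The process $W'$ is independent of $\Xi$, since its conditional law is the Wiener measure. Denote by $J'$ and $X'$ the analogues of $J_\theta$ and $X$ for the noise $W'$.

We first estimate $\sigma_L$. By \eqref{mom}, $I(0,1)\le\frac12L^{1/4}$ outside an event of probability at most $Ce^{-cL^{1/4}}$. In that case \eqref{freq} and \eqref{rate} give, for $t\le T_L$,
$$
|J_t|_\op\le2,\qquad\fn(E_t)\le CL^{3/5},\qquad s(\rho(t))\ge m^{-1/2}e^{-CL^{9/20}} .
$$
Hence $\sigma_L>T_L$.

Next let $\Pi$ be the orthogonal projection on $J'E^*$. There is a matrix $S$, depending only on $W'$, such that $\Pi J'\rho=J'\rho^*S$. Thus
$$
s(J'\rho')\ge s(J'\rho^*)\;s(S+e^{-9L}\Xi).
$$
If the last factor is smaller than $e^{-10L}$, some column of $S+e^{-9L}\Xi$ is within $\sqrt m\,e^{-10L}$ of the span of the others. Fix a column and condition on $W'$ and the other columns. A unit vector orthogonal to them has a coordinate of modulus at least $m^{-1/2}$. So the conditional probability of this event, for the given column, is at most $me^{-L}$.

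Altogether, outside an event of probability at most $e^{-L^{1/5}}$, we have $J_\theta\rho=J'\rho'$ and $s(J'\rho')\ge e^{-10L}s(J'\rho^*)$. Therefore
$$
X(E)\le X'(E^*)+10L .
$$
By \eqref{Xup} and H\"older's inequality, the exceptional event contributes at most $C[K^2]_6L^{6/5}e^{-L^{1/5}/6}\le C[K^2]_6$ to $[X(E)]_q$. Since $X'(E^*)$ has the law of $X(E^*)$, the lemma follows. \epf

\begin{Proposition}\label{lower}
Let $x$ be deterministic or have law $\mu$, and let $\fn(E)<\infty$. Then $\sup_t\E\,\fn(E_t)^3<\infty$. Moreover, every $\lambda_m$ is finite and
$$
\liminf_{m\to\infty}\lambda_m/m\ge-\nu/\pi .
$$
\end{Proposition}
\pf In this proof constants may depend on $\theta$ and on the law of $x$, but not on $m$. Let $K_i$ and $X_i$ be the variables $K$ and $X(E_{i\theta})$ for the interval $[i\theta,(i+1)\theta]$, and put $a_i=[\fn(E_{i\theta})^2]_2$. By the Markov property, Lemma \ref{gain}, \eqref{mom}, and \eqref{Xup} for $E^*$,
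$$
[X_i]_{12/5}\le C\big(\alpha_m+a_i^{5/6}\big).
$$
By \eqref{nup} and H\"older's inequality,
$$
a_{i+1}\le C[K_i^2]_{12}\,[X_i+K_i]_{12/5}\le C\big(\alpha_m+a_i^{5/6}\big)\le C\alpha_m+\tfrac12a_i .
$$
So $a_i\le C\alpha_m+a_0$ for all $i$. The first assertion follows, because $\fn(E_t)\le K_i\fn(E_{i\theta})$ on the $i$-th interval.

Now let $x$ have law $\mu$ and take $E=E^*$, so that $a_i\le C\alpha_m$. Lemma \ref{gain} with $q=1$ and \eqref{Xup} give
$$
\E X_i\le\nu\theta\alpha_m\,\E K^2+C\alpha_m^{5/6}.
$$
By the max--min principle, $-\log s_m(J_{k\theta})\le X_0+\dots+X_{k-1}$. Fatou's lemma yields
$$
-\lambda_m\le\nu\alpha_m\,\E K^2+C\alpha_m^{5/6}.
$$
Thus $\lambda_m$ is finite. Divide by $m$ and let $m\to\infty$. Then let $\theta\to0$, and observe that $\E K^2\to1$ by dominated convergence. \epf

\begin{Corollary}\label{KB}
Let $x\in H$ and $\fn(E)<\infty$. The averages over $[0,T]$ of the laws of $(w(t),E_t)$ are tight as $T\to\infty$. Every limit point is invariant, has first marginal $\mu$, and integrates $\|x\|^2+\fn(E)^3$. The same holds for the process of flags contained in $E_t$.
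\end{Corollary}
\pf Tightness and integrability follow from \eqref{mom}, Proposition \ref{lower} and lower semicontinuity. Invariance is the Krylov--Bogoliubov theorem. The first marginal is invariant for \eqref{ns}, so it equals $\mu$. \epf

\subsection{Growth of volumes}

We prove Theorem \ref{main}--ii). Let $h(x,E)$ be the probability that
\begin{equation}\label{vol}
\frac1t\log|\rho_1(t)\wedge\dots\wedge\rho_m(t)|\to\Sigma_m ,
\end{equation}
where $\rho$ is any basis of $E$. This event depends only on $u(t)$ for large $t$. So $h$ is continuous by Proposition \ref{couple}, and $h(x,E)=\E\,h(w(t),E_t)$ by the Markov property.

We use the following part of Ruelle's multiplicative ergodic theorem \cite{Ru}. Consider an ergodic cocycle of compact operators on a separable Hilbert space, with integrable $\log^+$ norm and finite top exponent. Then almost surely there is a proper closed subspace outside which every vector grows at the top rate.

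Apply this to the $m$-th exterior power of $J_t$, whose top exponent is $\Sigma_m$. For $\mu\times\P$-almost every $(x,W)$, \eqref{vol} holds for all $\rho$ outside the zero set of a nonzero continuous $m$-linear form. Such a set is negligible when $\rho_1,\dots,\rho_m$ are independent nondegenerate Gaussian vectors. By Fubini's theorem, for $\mu$-almost every $x$ we have $h(x,\cdot)=1$ on a dense set, and hence everywhere.

Now let $x$ be arbitrary and $\fn(E)<\infty$. If $\mu'$ is a limit point as in Corollary \ref{KB}, then $h(x,E)=\int h\,d\mu'=1$. Such subspaces $E$ are dense, so $h\equiv1$. \epf

\subsection{Simplicity and unique ergodicity}

We recall Ledrappier's theorem \cite{Led}, in the form given in \cite[Theorem 7.2]{Vi}. Let $T$ be a measure preserving map of a standard probability space, not necessarily invertible. Let $A(\omega)\in GL(2,\R)$, with $\log^+|A^{\pm1}|_\op$ integrable, generate a cocycle whose two exponents coincide almost everywhere. Consider a probability measure which is invariant under $(\omega,\ell)\mapsto(T\omega,A(\omega)\ell)$, where $\ell$ is a line in $\R^2$, and which projects to the given measure. Then its conditional measures satisfy $A(\omega)_*\pi_\omega=\pi_{T\omega}$ almost everywhere.

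\begin{Proposition}\label{simple}
We have $\lambda_{m-1}>\lambda_m$ for every $m\ge2$.
\end{Proposition}
\pf Suppose that $\lambda_{m-1}=\lambda_m$. Consider flags $E''\subset E'\subset E$ of dimensions $m-2$, $m-1$ and $m$, and take an invariant measure for $(x,E'',E',E)$ from Corollary \ref{KB}. Write $z=(x,E'',E)$, and $z_\theta$ for its image at time $\theta$. Given $z$, the space $E'$ corresponds to a line in the plane $E\ominus E''$. Let $\pi_z$ be the conditional law of this line. We identify these planes with $\R^2$ by a measurable choice of orthonormal bases.

Let $A(z,W)$ be the map from $E\ominus E''$ to $E_\theta\ominus E''_\theta$ given by $J_\theta$ followed by orthogonal projection. It generates a cocycle over the measure preserving map
$$
(z,W)\mapsto\big(z_\theta,\ W(\theta+\cdot)-W(\theta)\big).
$$
We have $|A|_\op\le|J_\theta|_\op$ and $\log^+|A^{-1}|_\op\le X(E)$. The integrability condition thus follows from \eqref{mom}, \eqref{Xup} and Corollary \ref{KB}.

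At time $t$ this cocycle has determinant of modulus $\det(J_t|E)/\det(J_t|E'')$. Its norm is at most $s_1(J_t)\cdots s_{m-1}(J_t)/\det(J_t|E'')$. By ii), its two exponents have sum $\lambda_{m-1}+\lambda_m$ and are at most $\lambda_{m-1}$. So they coincide. The noise $W$ is independent of the initial flag, and Ledrappier's theorem gives
\begin{equation}\label{inv}
A(z,W)_*\pi_z=\pi_{z_\theta}
\end{equation}
almost surely. Fix $z$ such that \eqref{inv} holds for almost every $W$.

Let $\rho$ consist of a basis of $E''$ followed by a basis of $E\ominus E''$. Let $g$ be a linear map of $E\ominus E''$, and define $\rho'$ by applying $g$ to the last two vectors of $\rho$. If $g$ is close enough to the identity, Proposition \ref{couple} provides Wiener processes $W,W'$ for which the solutions starting from $(x,\rho)$ and $(x,\rho')$ agree at time $\theta$ with positive probability.

On that event both noises lead to the same $z_\theta$, and $A(z,W)=A(z,W')g$. Applying \eqref{inv} to $W$ and to $W'$, we obtain $g_*\pi_z=\pi_z$. Invariance under small rotations forces $\pi_z$ to be uniform. But the uniform measure is not invariant under ${\rm diag}(a,1)$ for $a>1$. This is a contradiction. \epf

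We turn to iii). Corollary \ref{KB} provides an invariant measure $\mu_m$. To prove uniqueness, let $E,\tilde E\in\mathbb G_m$ evolve with the same $x$, of law $\mu$, and the same noise. The two largest singular values of the $m$-th exterior power of $J_t$ are $s_1\cdots s_m$ and $s_1\cdots s_{m-1}s_{m+1}$, where $s_i=s_i(J_t)$. So the sine of the angle between the $m$-vectors representing $E_t$ and $\tilde E_t$ is at most
$$
\frac{(s_1\cdots s_m)^2}{\det(J_t|E)\det(J_t|\tilde E)}\cdot\frac{s_{m+1}}{s_m}.
$$
By ii) and Proposition \ref{simple}, this tends to zero almost surely. Any two invariant measures have first marginal $\mu$, so they can be realized as the laws of $(x,E)$ and $(x,\tilde E)$ with a common $x$. Letting $t\to\infty$, we see that they agree on bounded Lipschitz functions. Hence they are equal.

Next, $\log\det(J_t|E)=\int_0^t\Theta(w(s),E_s)\,ds$. By the estimate used for \eqref{rate}, $|\Theta|\le Cm(\fn(E)^2+\|x\|^2)$, so $\Theta$ is $\mu_m$-integrable. Birkhoff's theorem and ii) give $\Sigma_m=\int\Theta\,d\mu_m$. This proves iii).

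It remains to prove Weyl's law. Every orthonormal family satisfies $\sum_{i\le m}\|v_i\|^2\ge\alpha_1+\dots+\alpha_m$. For $0<a<1$, the same estimate and Young's inequality give
$$
\Theta(x,E)\le-(1-a)\nu(\alpha_1+\dots+\alpha_m)+C_am\|x\|^{4/3}.
$$
Integrating with respect to $\mu_m$, we find $\limsup\Sigma_m/m^2\le-\nu/(2\pi)$. With Proposition \ref{lower} this shows that $\Sigma_m/m^2\to-\nu/(2\pi)$. Since the exponents decrease, $\lambda_m$ is at most the average of the $\lambda_i$ with $(1-a)m<i\le m$. Hence
$$
\limsup_{m\to\infty}\frac{\lambda_m}m\le-\Big(1-\frac a2\Big)\frac\nu\pi .
$$
Letting $a\to0$ and using Proposition \ref{lower} again, we obtain $\lambda_m/m\to-\nu/\pi$. Theorem \ref{main} is proved. \epf

\end{document}
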